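# Floer theory on stratified toric spaces and homological mirror symmetry in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Auroux, Efimov and Katzarkov proved homological mirror symmetry for Mumford curves with an A-model supported on the critical locus of the mirror superpotential, and proposed that the same should be possible in higher dimensions. We carry out this proposal in Morse-theoretic form. To a projective variety over the Novikov field with a decomposition into pairs of pants we attach a union of toric manifolds, and we define its Fukaya category by counting gradient trees that propagate between the strata. The Floer complexes are finite-dimensional, generated by the intersection points whose angles satisfy an explicit inequality. We prove that this category is Morita equivalent to the derived category of the variety, in every dimension and characteristic and without choosing an embedding. The counts converge because each affinoid piece has a basis of functions that diagonalizes all of its monomial valuations at once.

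## 1. Introduction

The mirror of a variety that is not Calabi–Yau is usually a Landau–Ginzburg model, constructed from an embedding of the variety into a toric or abelian variety [AAK, GKR]. Coherent sheaves on the variety have been compared with the A-model of such a mirror for pairs of pants [Na], for a genus 2 curve at the level of cohomology [Ca], and, by a fully faithful functor, for hypersurfaces and complete intersections in algebraic tori [AA]. These A-models depend on the embedding, although the derived category does not.

For curves, Auroux, Efimov and Katzarkov [AEK] removed this dependence. They keep only the critical locus of the superpotential, a trivalent configuration of spheres, and count discs that pass from one sphere to another through the nodes. The resulting category is the derived category of a Mumford curve. Their final section sketches a similar picture for any variety assembled from higher-dimensional pairs of pants, but stops short of a definition or a precise conjecture. In this paper we give a definition and prove the equivalence.

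One new feature already appears in the basic building block.

**Example 1.1.** Let $X$ be $\mathbb P^n$ with $n+2$ hyperplanes in general position. Its mirror $M$ is the union of the coordinate $n$-planes in $\mathbb C^{n+2}$. A stratum of codimension $k\ge1$ in $M$ lies in $k+2$ strata of the next dimension. Two Lagrangians meeting on it therefore make $k+2$ angles $\theta_i\in(0,1)$, measured in full turns. We shall find that the intersection point is a Floer generator exactly when $\sum\theta_i<1$ or $\sum\theta_i>k+1$.

For $n=1$ and $m\geq 0$, the mirror of $\mathcal O(m)$ makes $m/3$ turns in each of the three components. After perturbation it meets the mirror of $\mathcal O$ at the origin, and in $\lceil m/3\rceil$ points of degree 0 in each component. The origin has degree 0 if $m\equiv0$, has degree 1 if $m\equiv1$, and is not a generator if $m\equiv 2\pmod 3$. In each case the Euler characteristic is $m+1$.

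Let $K$ be the Novikov field over an arbitrary field $\Bbbk$, with valuation ring $\mathcal O_K$ and maximal ideal $\mathfrak m$. A *cell* is a Delzant polyhedron $\tau$ that has a vertex and whose recession cone is generated by part of a lattice basis. Let $\mathrm{Aff}(\tau)$ be the group of affine functions on $\tau$ with integral slope and real constant term. Let $\mathcal O_K\langle\tau\rangle$ be the $T$-adically completed monoid algebra of its nonnegative elements, with monomials $z^\ell$ and with $z^c=T^c$ for constants $c$.

Let $\Sigma$ be a finite complex of cells glued along faces. We write $\rho\le\tau$ for faces and $\tau^\circ$ for the relative interior. The rays of the recession cones, identified along faces, are the *ends* of $\Sigma$. We assume that each cell is embedded in $\Sigma$ and that its rays give distinct ends.

**Definition 1.2.** Let $X$ be a smooth projective variety of dimension $n$ over $K$. A *pair-of-pants decomposition* of $X$ with tropicalization $\Sigma$ consists of a proper formal model $\mathfrak X$ over $\mathcal O_K$ to which some ample line bundle extends, an open cover $\{\mathfrak U_\tau\}$ indexed by the cells, and invertible sheaves $\mathcal O^\ell$ of meromorphic functions on $\mathfrak U_\tau$ for $\ell\in\mathrm{Aff}(\tau)$. We require the following.

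1. $\mathfrak U_\tau\cap\mathfrak U_{\tau'}$ is the union of the $\mathfrak U_\rho$ over the common faces $\rho$, and $\mathcal O^\ell$ restricts to $\mathcal O^{\ell|_\rho}$ on $\mathfrak U_\rho$.
2. Locally $\mathfrak U_\tau$ has a smooth morphism to $\operatorname{Spf}\mathcal O_K\langle\tau\rangle$ such that $z^\ell$ generates $\mathcal O^\ell$ and $\mathfrak U_\rho$ is the preimage of the toric open set of $\rho$.
3. Let $Y_\tau^\circ$ be the part of the special fibre that lies in $\mathfrak U_\tau$ and in no $\mathfrak U_\rho$ with $\rho<\tau$, and let $Y_\tau$ be its closure. Then $Y_\tau\cong\mathbb P^k$ with $k=n-\dim\tau$, and $Y_\tau^\circ$ is the complement of $k+2$ hyperplanes in general position.

The generic fibre of $\mathfrak U_\tau$ is denoted by $U_\tau$. The mirror $M$ is the union of the toric symplectic manifolds $M_\tau$ with moment polyhedra $\tau$, glued along toric strata. In Section 3 we define an $A_\infty$-category $\mathcal F(M)$ of Lagrangian sections of $M\to\Sigma$, with a stop at each end. Its operations are weighted counts of propagating gradient trees.

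**Theorem 1.3.** *Let $X$ have a pair-of-pants decomposition with mirror $M$. The counts defining $\mathcal F(M)$ converge and satisfy the $A_\infty$-relations. Each Floer complex has one generator for each intersection point on a top-dimensional stratum, and one for each other intersection point satisfying the inequality of Example 1.1. There is an equivalence*
$$\operatorname{Perf}\mathcal F(M)\simeq\operatorname{Perf}(X).$$

The theorem applies to the curves of [AEK]. It also applies to tropically smooth hypersurfaces of every degree in $\mathbb P^{n+1}$, and to tropically smooth hypersurfaces in other toric varieties and in abelian varieties (Section 6).

**Remark 1.4.** As proposed in [AEK], the weights of the trees are coefficients in expansions of local functions on $X$, so they are not determined by the symplectic form alone. We count gradient trees in place of holomorphic discs, and we expand in the bases of Theorem 3.4 in place of monomials. We do not compare $\mathcal F(M)$ with the Fukaya category of a Landau–Ginzburg model.

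**Remark 1.5.** Condition 3 can be weakened to the requirement that the $Y_\tau$ be irreducible and the $\mathfrak U_\tau$ affine. This allows, for instance, products of pairs of pants. One then omits the balancing condition of §3.1, and an intersection point $x$ contributes the vector space $H^*(Y_\tau,N_x)$ of Proposition 3.10 to the Floer complex. The proof of the equivalence is unchanged.

Section 2 explains the convergence problem that arises in dimension at least two and discusses earlier work. Section 3 constructs the A-model, using a theorem on bases that is proved in Section 4. Section 5 proves the equivalence, and Section 6 gives examples.

## 2. Motivation and comparison with other approaches

Nothing in this section is used in the proofs.

### 2.1. Expansions near a corner

In [AEK], a disc that enters a node with degree $a$ and leaves it with degree $b$ is weighted by the coefficient of $t_{out}^b$ in the Taylor series of $t_{in}^{-a}$. The same rule is suggested there for all dimensions. The difficulty is that a trajectory can now run along a wall before it enters a top-dimensional stratum.

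On the pair of pants $z_1+z_2+z_3+z_4=0$, along the wall where $z_1$ is small, we have
$$\frac{z_2}{z_4}=-\sum_{N\ge0}\frac{z_2(-z_1)^N}{(z_2+z_3)^{N+1}}.$$
In the adjacent quadrant where $z_1$ and $z_4$ are both small, the $N$th term begins with $\pm z_2z_1^N/z_4^{N+1}$. All these terms have valuation zero at the vertex. The other wall of the quadrant similarly produces the terms $z_2z_4^N/z_1^{N+1}$, and the two series cannot be multiplied. So there is no evident bound on the number of triangles of small area near the corner.

The remedy is to change the basis. Consider the affinoid of a closed edge, given by $tt'=q$ with $1-t$ and $1-t'$ inverted. The powers of $t$ are not a basis for it, since the series for $(1-t)^{-1}$ diverges at an end point. The functions
$$b_N=\frac{t^N}{(1-t)^{\lceil N/2\rceil}},\qquad b_{-N}=\frac{t'^N}{(1-t')^{\lceil N/2\rceil}}\qquad(N\ge0)\tag{2.1}$$
are a basis. Indeed, $b_0,\dots,b_N$ span the rational functions of $t$ with poles of order at most $\lceil N/2\rceil$ at $1$ and $\lfloor N/2\rfloor$ at $\infty$.

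Along the edge, $b_N$ has the same valuation as $t^N$, so it still corresponds to a homotopy class of strips. Theorem 3.4 provides such a basis on every closed cell. All expansions then converge up to the boundary.

### 2.2. Earlier work

Gradient trees serve as a model for holomorphic discs in cotangent bundles [FO], in torus fibrations [KS], and in mirrors of toric varieties [Ab]. Our treatment of critical points on the boundary of a cell is close to that of Laudenbach [La]. From [AEK] we take the idea of propagation and the plan of the proof, in which a large complex is computed locally and then reduced by homological perturbation.

The balanced sections of §3.1 are essentially Tsutsui's $C^\infty$-divisors [Ts]. He attaches graded modules of local Morse data to them, and proves Riemann–Roch formulas for tropical curves and for Hessian integral affine manifolds. The two regions of angles in Example 1.1 resemble the two simplices of the coamoeba that underlies the Lagrangian pair of pants [Ma].

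Theorem 3.4 is an affinoid counterpart of the valuatively independent bases studied for Calabi–Yau degenerations in [Li, BL]. Its proof is a graded form of the Raynaud–Gruson argument that countably generated flat Mittag-Leffler modules are projective [RG].

## 3. The A-model: Floer theory on stratified toric spaces

### 3.1. Objects and morphisms

Let $\tau$ have codimension $k\ge1$. It is a facet of $k+2$ cells $\sigma_1,\dots,\sigma_{k+2}$, and the $D_i=Y_{\sigma_i}$ are the hyperplanes of $Y_\tau$. A cell $\sigma\ge\tau$ is determined by the set $I(\sigma)=\{i:\sigma_i\le\sigma\}$, which can be any set of at most $k$ indices. Let $u_i$ be the cellwise affine function on the star of $\tau$ that is the primitive equation of $\tau$ in $\sigma_i$ and vanishes on the other $\sigma_j$.

If $\psi$ is an integral cellwise affine function on the star, the sheaves $\mathcal O^\psi$ glue to a line bundle on $Y_\tau$. Let $\deg_\tau\psi$ be minus its degree, and extend $\deg_\tau$ linearly to real $\psi$. Then $\deg_\tau u_i=1$, and $\deg_\sigma\psi=\deg_\tau\psi$ whenever $\tau\le\sigma$ and $\dim\sigma<n$. The functions with $\deg_\tau\psi=0$ are called *tropically affine*. They embed the open star in an affine space.

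Compactify each cell by adding a face at infinity for each nonzero face of its recession cone. Composing bump functions with tropically affine coordinates gives a finite partition of unity $\{\varrho_a\}$ with the following properties. The function $\varrho_a$ is supported in the star of a cell $\tau_a$, and $\deg_\tau(d\varrho_a)=0$ at every point of every lower-dimensional cell $\tau$. Far out along an end $e$ we have $\partial_e\varrho_a=0$, and $\varrho_a=0$ there unless $e$ is a ray of $\tau_a$.

For each ray $e$ of $\tau_a$, choose a tropically affine function $\lambda_{e,a}$ with $\partial_{e'}\lambda_{e,a}=\delta_{ee'}$ for all rays $e'$ of $\tau_a$. Patching these and subtracting a large constant gives functions $\lambda_e$ and *collars* $\Sigma_e=\{\lambda_e\ge0\}$. The collar $\Sigma_e$ meets only open cells that have the ray $e$. We have $\partial_e\varrho_a=0$ on $\Sigma_e$ and $\partial_e\lambda_{e'}=\delta_{ee'}$ on $\Sigma_e\cap\Sigma_{e'}$. Let $\tau^1$ be the compact part of $\tau$ where all $\lambda_e\le1$.

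A *Lagrangian section* of $M$ is given by a coset $f_\tau+\mathrm{Aff}(\tau)$ of smooth functions on each cell. These cosets must be compatible with restriction to faces, and $\partial_ef_\tau$ must be constant on each collar. Over $\tau^\circ$ the section is the graph of $df_\tau$, taken modulo integral covectors. The elements of the cosets are called *phases*.

**Definition 3.1.** A *brane* $L$ is a Lagrangian section with integral slopes $\partial_ef_\tau$, together with a line bundle $\mathcal L$ on $X$ and, for each phase $\phi$ on $\tau$, an invertible sheaf $\mathcal L^\phi$ of meromorphic sections of $\mathcal L$ on $\mathfrak U_\tau$. These sheaves are compatible with restriction, satisfy $\mathcal L^{\phi+\ell}=\mathcal O^\ell\mathcal L^\phi$, and have generic fibre $\mathcal L$ when all $\partial_e\phi$ vanish.

In terms of local generators, this structure lifts the transition functions of the section to monomials times units. The units play the role of the unitary local system in [AEK]. A continuous, cellwise smooth function $g$ moves a brane by replacing each phase $\phi$ with $\phi+g$ and keeping the sheaves.

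Let $x\in\tau^\circ$ with $\dim\tau<n$, and choose compatible phases $\phi$ on the cells containing $\tau$. The sheaves $\mathcal L^\phi$ glue to a line bundle $N_\phi$ on $Y_\tau$. The number
$$\kappa_L(x)=\deg N_\phi+\deg_\tau(d\phi(x))$$
does not depend on the choice of $\phi$. We call $L$ *balanced* if $\kappa_L=0$. This constrains the sum of the $k+2$ directions in which $L$ approaches $M_\tau$.

**Lemma 3.2.** *Every line bundle on $\mathfrak X$ underlies a balanced brane. There is a continuous, cellwise smooth function $h$ with $\deg_\tau(dh)=1$ on all lower-dimensional cells and $\partial_eh=1$ on all collars.*

*Proof.* Give the zero section the sheaves $\mathcal O^\ell\otimes\mathcal L$. On $\tau$, its $\kappa$ equals the degree $d_\tau$ of $\mathcal L$ on $Y_\tau$. Moving the brane by $g$ adds $\deg_\tau(dg)$ to $\kappa$. On the star of $\tau_a$ put $\psi_a=-d_{\tau_a}u_1$. By the Leibniz rule, $g=\sum\varrho_a\psi_a$ makes the brane balanced. For $h$, use $\psi_a=u_1+\sum_e\lambda_{e,a}$ instead. In both formulas the term in $u_1$ is omitted if $\dim\tau_a=n$. ∎

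Fix a countable collection of balanced branes that includes one for each power of an ample line bundle. List them so that each occurs infinitely often. Let $L_j$ be the $j$th brane moved by $(1-2^{-j})h+h_j'$, where $h'_j$ is $C^1$-small and vanishes on the collars.

For $i<j$, a phase of the pair $(L_i,L_j)$ is a difference $\phi=\phi_j-\phi_i$, and we put $\mathcal H^\phi=\mathcal Hom(\mathcal L_i^{\phi_i},\mathcal L_j^{\phi_j})$. The function $\kappa=\kappa_{L_j}-\kappa_{L_i}$ takes values in $(0,1)$. The slopes $\partial_e\phi$ are never integers. A section of $\mathcal H^\phi$ is a regular morphism $\mathcal L_i\to\mathcal L_j$ on $U_\tau$ when these slopes are all positive.

The intersection points of $L_i$ and $L_j$ correspond to the points $x\in\tau^\circ$ at which some phase is critical along $\tau$. We require that there be finitely many, and that near each of them a compatible system of phases have the form
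$$\phi^x=\tfrac12\bigl(|y_+|^2-|y_-|^2\bigr)+\sum_i\theta_iu_i,\qquad 0<\theta_i<1.\tag{3.1}$$
Here $y=(y_+,y_-)$ is a coordinate system on $\tau$, pulled back by a cellwise affine retraction. We put $\operatorname{ind}x=\dim y_-$ and $N_x=N_{\phi^x}$.

This requirement can be met by induction on $j$. First make the phases of $L_j$ cellwise affine near the vertices. A generic $h'_j$ of this kind makes the critical points nondegenerate and the normal slopes nonintegral. It also makes the intersection points with different $L_i$ distinct, apart from the vertices. Finally, use a cutoff function to replace $\phi^x$ near $x$ by its restriction to $\tau$ plus its normal linear part. This change is $C^1$-small and vanishes on $\tau$, so it creates no new intersection points.

**Definition 3.3.** An intersection point $x$ in a cell of codimension $k$ is *essential of degree $\operatorname{ind}x$* if $k=0$ or $\sum\theta_i<1$. It is *essential of degree $\operatorname{ind}x+k$* if $k\ge1$ and $\sum\theta_i>k+1$. The Floer complex $CF(L_i,L_j)$ is the $K$-vector space spanned by the essential points.

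### 3.2. Labels and gradient flows

The weights of our trees are defined by the following result, which is proved in Section 4.

**Theorem 3.4.** *Fix $i<j$. On each cell $\sigma$ there is a countable family of sections $b\in\Gamma(\mathfrak U_\sigma,\mathcal H^{\phi_b})$ with the following properties. For $c\in\mathbb R$, call $\beta=T^cb$ a* label *of $\sigma$, with phase $\phi_\beta=\phi_b+c$.*

*(a) Let $\tau\le\sigma$, and let $\phi$ be a phase on $\tau$. The sections of $\mathcal H^\phi$ over $\mathfrak U_\tau$ are exactly the series $\sum a_\beta\beta$ in labels of $\sigma$ such that $a_\beta\in\Bbbk$, $\phi_\beta\ge\phi$ on $\tau$, and $\min_\tau(\phi_\beta-\phi)\to\infty$. The series is unique.*

*(b) There is $\gamma_0>0$ such that, when a label $\beta'$ of $\tau$ is expanded in this way, every term satisfies $\min_\tau(\phi_\beta-\phi_{\beta'})\in\{0\}\cup[\gamma_0,\infty)$.*

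*(c) If $\dim\sigma=n$, there is exactly one $b$ for each phase modulo constants.*

Thus the labels on a top-dimensional cell correspond to homotopy classes of strips in $M_\sigma$.

Around each intersection point choose a small box $\{|y|\le r,\ u_i\le r\}$ on which (3.1) holds, with the boxes disjoint. All flows below are upward gradient flows. A Morse–Smale pair is *Euclidean* if the metric is standard in a Morse chart at each critical point.

**Lemma 3.5.** *Let $\eta>0$. For each cell $\sigma$ and each phase $\phi$ on it, there is a Euclidean Morse–Smale pair $(\tilde\phi,g)$ near $\sigma^1$ with the following properties.*

*(a) We have $|\tilde\phi-\phi|<\eta$. The gradient points strictly inward along the facets of $\sigma$. Along $\lambda_e=1$ it points strictly outward if $\partial_e\phi>0$, and strictly inward otherwise.*

*(b) The critical points correspond to the intersection points $x\in\tau^\circ$, $\tau\le\sigma$, near which*
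$$\phi=c+\phi^x+\sum_{i\in I(\sigma)}n_iu_i\quad\text{with all }n_i<0.$$
*The index is $\operatorname{ind}x+|I(\sigma)|$, and the critical value is within $\eta$ of $\phi(x)$.*

*(c) In the box, the local ascending manifold of this critical point is $\{y_-=0,\ u=\mathrm{const}\}$, and its local descending manifold is $\{y_+=0\}$.*

*(d) Outside the boxes of half size, the metric is uniformly equivalent to a fixed one, and $|d\tilde\phi|$ is bounded below by a positive constant independent of $\phi$ and $\eta$.*

*Proof.* Let $u_F$ be the primitive equation of a facet $F$. Choose a metric on $\sigma$ that is Euclidean in the coordinates $(y,u)$ on the boxes, makes $du_F$ and $du_{F'}$ orthogonal near $F\cap F'$, and has $\nabla\lambda_e=\partial_e$ near $\lambda_e=1$. These are convex conditions on the dual metric, and they can be satisfied locally. Put
$$\tilde\phi=\phi-\sum_F\chi(u_F),$$
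where $\chi$ vanishes on $[\varepsilon,\infty)$ and is decreasing and strictly convex on $(-\infty,\varepsilon)$. If $\varepsilon$, $\chi(0)$ and $1/|\chi'(0)|$ are small enough, then (a) holds.

Given a point $p$, let $\rho$ be the face cut out by the facets with $u_F(p)<\varepsilon$. Then $p$ is within $O(\varepsilon)$ of $\rho$, and $d\tilde\phi=d\phi$ on $T\rho$. Modulo integral covectors, $d\phi|_{T\rho}$ is independent of $\phi$, and on $\rho$ it vanishes only at intersection points. Compactness gives (d).

Consider the box of $x\in\tau^\circ$. If $\phi$ is not critical along $\tau$ at $x$, the box contains no critical point. Otherwise, in the box,
$$\tilde\phi=c+\tfrac12\bigl(|y_+|^2-|y_-|^2\bigr)+\sum_{i\in I(\sigma)}\bigl((\theta_i+n_i)u_i-\chi(u_i)\bigr).$$
The $i$th summand has a critical point only if $n_i<0$, and this point is then a unique nondegenerate maximum. This proves (b) and (c).

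Rescaling the $u_i$-directions of the metric near the critical point makes the pair Euclidean and preserves (c). Every trajectory between distinct critical points leaves the boxes. Hence a small perturbation of the metric outside the boxes gives the Morse–Smale condition. ∎

We choose these data once for each pair $i<j$, each cell, and each phase modulo constants. The number $\eta$ is chosen small for each pair. Finally, we transport each datum by a generic small affine transformation of the affine span of its cell. This preserves the lemma, up to a $C^1$-small deformation in (c).

An *extended generator* is a pair $(x,\beta)$, where $\beta$ is a label and $x$ gives a critical point of $\tilde\phi_\beta$. Its degree is the Morse index, and its *action* is $\phi_\beta(x)$. Let $\widetilde{CF}(L_i,L_j)$ be the space of series of extended generators with coefficients in $\Bbbk$ and action tending to infinity. This is a Banach space over $K$, where $T^c$ acts on the labels.

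### 3.3. $A_\infty$-operations: trees

Fix $i_0<\dots<i_d$.

**Definition 3.6.** A *tree* is a continuous map from a planar rooted metric tree with $d$ leaves to $\bigcup\sigma^1$. The complementary regions are marked by $L_{i_0},\dots,L_{i_d}$, and the tree is oriented towards the root. Each segment carries a cell $\sigma$ and a label $\beta$ of $\sigma$ for the two adjacent branes, and is a flow line of $\tilde\phi_\beta$. The leaves and the root are semi-infinite and converge to extended generators. There are two kinds of vertices.

- At a *product*, two segments in a cell $\sigma$ meet and one segment in $\sigma$ leaves. The weight is the coefficient of the outgoing label in the product of the incoming labels.
- At a *crossing*, a segment in a facet $\tau$ of $\sigma$ stops and a segment in $\sigma$ starts. The weight is the coefficient of the outgoing label in the expansion of the incoming one.

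The *weight* of the tree is the product of the weights of its vertices. Its *area* is the action of the output minus the sum of the actions of the inputs.

A tree without vertices is an ordinary Morse trajectory, taken modulo translation. We consider only labellings of nonzero weight.

Signs are defined as for ordinary gradient trees. Read from the root, a tree follows the downward flow in a cell, and a crossing is forced whenever it reaches a facet. Given its labels, it is therefore determined by a point of the descending manifold of the output and by the total lengths of the $d-2$ internal edges of the underlying trivalent tree. For $d=1$ one divides by translation instead. The moduli space is cut out of this oriented parameter space by the co-oriented ascending manifolds of the inputs. We give a rigid tree the sign that this presentation gives to an ordinary tree [Ab, Me].

Define $\tilde\mu^d$ by summing, over all rigid trees with the given inputs, the sign times the weight times the output.

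**Lemma 3.7.** *The areas of trees for $L_{i_0},\dots,L_{i_d}$ are bounded below. For given inputs, only finitely many labellings support trees of area less than a given number. No limit of trees with a fixed labelling meets $\{\lambda_e=1\}$.*

*Proof.* At a vertex, call the outgoing phase minus the sum of the incoming phases the *jump*. By Theorem 3.4(a), the jump is nonnegative on the closed cell of the incoming segments. Each edge of the underlying trivalent tree has at most $n$ crossings, so the number of segments is bounded. By Lemma 3.5,
$$\text{area}=\sum_{\text{segments}}(\text{increase of }\tilde\phi)+\sum_{\text{vertices}}(\text{value of the jump})+O(\eta).\tag{3.2}$$
This gives the lower bound. An upper bound on the area bounds the minimum of every jump. Theorem 3.4(a) then leaves finitely many choices for each label, working from the leaves to the root.

Suppose that a limit of trees touches $\{\lambda_e=1\}$. The flows are transverse to this hypersurface, so the contact occurs at a vertex, possibly a collision of several vertices. The incoming flows there point outward and the outgoing flow points inward. Thus the incoming slopes $\partial_e\phi$ are positive and the outgoing slope is negative. This is impossible, because nonnegative jumps have nonnegative slope along $e$. ∎

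### 3.4. The $A_\infty$-relations

To describe degenerations, we allow *generalized vertices*. Such a vertex has $s\ge1$ incoming segments, all in one cell $\tau$, and an outgoing segment in any cell $\sigma\ge\tau$. Its *excess* is $s+\dim\sigma-\dim\tau-2$, and we require this to be nonnegative. Products and crossings are the vertices of excess zero.

**Lemma 3.8.** *For generic affine perturbations, all moduli spaces of generalized trees are regular. With inputs $p_1,\dots,p_d$ and output $q$, the dimension is*
$$|q|-\sum|p_i|+d-2-(\text{total excess}).$$

*Proof.* Different segments of a tree use different Morse data, since they differ in the pair of branes or in the cell. Consider the universal family over the affine perturbations of these data. We claim that, for the part of the tree preceding any point, evaluation at the far end of the last segment is a submersion onto the open cell of that segment.

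For a leaf, this follows by translating the ascending manifold. At a vertex, the incoming subtrees use disjoint sets of data. Their fibre product is therefore transverse and again submerses onto $\tau^\circ$. If $\sigma=\tau$, flowing preserves this property. If $\sigma>\tau$, the next segment starts at a point $y\in\partial\sigma$ and ends at a point $y'\in\sigma^\circ$. An affine vector field can vanish at $y$ and take any value at $y'$, so perturbing the datum of this segment moves $y'$ freely. This proves the claim.

At the root, translation makes the descending manifold transverse. Trees without vertices are regular by the Morse–Smale condition. The theorems of Sard and Fubini now give regularity for all of the countably many types at once.

Finally, codimensions add at a vertex, increase by $\dim\sigma-\dim\tau$ on passing into $\sigma$, and drop by one along each finite segment. This gives the dimension formula. ∎

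**Theorem 3.9.** *The operations $\tilde\mu^d$ are well defined and bounded, and they satisfy the $A_\infty$-relations.*

*Proof.* We use the following result [We, Theorem 2.3 and Remark 2.4]. For a Euclidean Morse–Smale pair on a closed manifold, the spaces of finite, half-infinite and infinite trajectories are compactified by broken trajectories to manifolds with corners. The evaluation maps are smooth, and the trajectories of length zero form one further boundary face. We apply this after extending each datum to a closed manifold. By Lemma 3.7, the extension plays no role.

A sequence of trees with fixed labels thus has a subsequence along which some segments break and others shrink to points. A segment of positive length ends in the interior of its cell. Hence the segments arriving at a collapsed cluster of vertices all lie in the same cell, and the cluster is a generalized vertex of positive excess.

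By Lemma 3.8, each breaking and each unit of excess lowers the dimension by one. So the zero-dimensional moduli spaces are finite. Together with Lemma 3.7, this shows that $\tilde\mu^d$ is well defined and bounded.

The ends of a one-dimensional moduli space are once-broken trees and trees with one vertex of excess one. Breaking takes place in the interior of a cell, exactly as for ordinary gradient trees. The broken ends therefore give the terms of the $A_\infty$-relation, with the usual signs. A vertex of excess one is of one of three types, and each type has two resolutions.

*Case 1: three segments meet in one cell.* The resolutions are the two ways of bracketing the product. Summed over the intermediate label, their weights agree by associativity.

*Case 2: a segment passes from $\tau$ to $\sigma$ in codimension two.* The resolutions pass through the two cells between $\tau$ and $\sigma$. By uniqueness in Theorem 3.4(a), the total weight of each is the coefficient in the direct expansion from $\tau$ to $\sigma$.

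*Case 3: two segments in a facet $\tau$ meet and continue in $\sigma$.* Either the segments multiply in $\tau$ and then cross, or they cross separately and multiply in $\sigma$. The total weights agree because restriction from $\mathfrak U_\sigma$ to $\mathfrak U_\tau$ is multiplicative.

For each choice of intermediate labels, each resolution has exactly one end at the given generalized tree. For all but the last resolution, this is the boundary face where one length vanishes. For the last one, let $Z_1,Z_2\to\tau$ be the evaluation maps of the incoming subtrees, which are transverse. The flows in $\sigma$ are transverse to $\tau$. Hence, near $\tau$, the fibre product of the two flow-outs is a manifold with boundary $Z_1\times_\tau Z_2$. The remaining conditions are transverse on this boundary, so there is again exactly one end.

In Case 1 the two ends have opposite signs, as for ordinary trees. In Cases 2 and 3, fix intermediate labels for both resolutions. The resolutions then lie on the two sides of a wall in the parameter space of §3.3. The evaluation map at the leaves is continuous across this wall and smooth on either side. The two moduli spaces therefore join into one oriented curve, and their ends have opposite signs.

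All ends with positive excess cancel, and the relations follow. ∎

### 3.5. Propagation through intersection points

We now reduce $\widetilde{CF}$ to the finite-dimensional space $CF$. Let $C_x$ be the $\Bbbk$-span of the extended generators at $x$ of action zero. Then $\widetilde{CF}=\bigoplus_xC_x\hat\otimes K$.

**Proposition 3.10.** *If $\eta$ is small, there is $\gamma>0$ such that every rigid tree with one input has area zero or at least $\gamma$. The trees of area zero define a differential $\delta_0$ on each $C_x$. For $x\in\tau^\circ$,*
$$H^*(C_x,\delta_0)\cong H^{*-\operatorname{ind}x}(Y_\tau,N_x).$$
*This space has rank one, in the degree given by Definition 3.3, if $x$ is essential. Otherwise it vanishes.*

*Proof.* Suppose that the tree leaves the box of its input. By Lemma 3.5(d), the first sum in (3.2) is bounded below by a positive constant independent of $\eta$. For small $\eta$, the area is then at least some $\gamma>0$.

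Otherwise both ends of the tree lie at the same point $x$. By Lemma 3.5(b), their degrees differ by the number of crossings. A rigid tree thus has exactly one crossing, from a cell $\sigma'$ to a cell $\sigma$.

Conversely, take generators $(x,\beta')$ and $(x,\beta)$ in such cells. By Lemma 3.5(c) they are joined by exactly one tree in the box. Up to a sign depending only on degrees, its sign is the incidence sign of the two cells. Its area is the value at $x$ of the affine function $\phi_\beta-\phi_{\beta'}$, which is constant on $\tau$.

At any vertex of $\sigma'$, this function either equals its minimum or exceeds it by at least the lattice length of some edge. By Theorem 3.4(b), the area is therefore zero or at least $\gamma$, after decreasing $\gamma$.

Put $\Gamma=\Gamma(Y^\circ_\tau,N_x)$, and let $\Gamma_i\subset\Gamma$ be the subspace of sections with no pole along $D_i$. Let $\sigma\ge\tau$. Theorem 3.4(a), applied to the face $\tau$, shows that the labels of $\sigma$ whose phase equals $\phi^x$ on $\tau$ reduce to a basis of $\Gamma$. Applied to the face $\sigma_i$, it shows that those with $n_i\ge0$ form a basis of $\Gamma_i$. Therefore
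$$C_x=\bigoplus_{\sigma\ge\tau}\Bigl(\Gamma\Big/\sum_{i\in I(\sigma)}\Gamma_i\Bigr)\bigl[-\operatorname{ind}x-|I(\sigma)|\bigr],\tag{3.3}$$
and $\delta_0$ is the signed sum of the quotient maps.

The summand for $\sigma$ is the local cohomology of $N_x$ along $Y_\sigma^\circ$. This stratum is affine and is a complete intersection in the affine open set $Y_\tau\cap\mathfrak U_\sigma$. So its local cohomology occurs only in degree $|I(\sigma)|$. Thus (3.3) is the Cousin complex of the stratification, and it computes $H^*(Y_\tau,N_x)$ [Ke].

If $k=0$, this cohomology is $\Bbbk$. If $k\ge1$, then $\deg N_x=\kappa(x)-\sum\theta_i$ is an integer strictly between $-k-2$ and $1$. In this range a line bundle on $\mathbb P^k$ has cohomology only if its degree is $0$ or $-k-1$, and the cohomology then has rank one. These two cases are the two inequalities of Definition 3.3. ∎

For each $x$, choose a contraction $(\iota_x,\pi_x,G_x)$ of $C_x$ onto its cohomology. This means that $\pi\iota=1$, $1-\iota\pi=\delta_0G+G\delta_0$, and $G^2=G\iota=\pi G=0$. The matrix entries of $-G_x$ are the *propagation coefficients*. They vanish when $x$ lies in a top-dimensional cell.

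**Definition 3.11.** A *propagating tree* is a planar configuration of rigid trees, none of which is a tree of area zero with one input. At each node, the output of one component and an input of the next lie at the same intersection point, and the node is weighted by the corresponding propagation coefficient. The free inputs are weighted by $\iota$ and the free output by $\pi$. The operation $\mu^d$ on $CF$ is the weighted count of propagating trees.

Write $\tilde\mu^1=\delta_0+\delta$. Then, for example, $\mu^1=\sum_{s\ge0}\pi\delta(-G\delta)^s\iota$. Since $G\delta$ raises valuations by at least $\gamma$, the operator $1+G\delta$ is invertible and all these sums converge.

The homological perturbation lemma [CL] now applies. It shows that the $\mu^d$, with the Koszul signs of homotopy transfer, satisfy the $A_\infty$-relations. It also shows that $\iota$ extends to an $A_\infty$-quasi-isomorphism from $CF$ to $\widetilde{CF}$.

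Let $\mathcal F^\to$ be the directed category whose morphism spaces are $CF(L_i,L_j)$ for $i<j$, multiples of a strict unit for $i=j$, and zero for $i>j$. Suppose that $L_i$ and $L_j$ come from the same brane. Section 5 shows that there is a unique class of degree zero whose image in $\widetilde{CF}$ has the identity section as its component at every vertex of $\Sigma$. We call it the *continuation class*. Following Abouzaid and Seidel (see [GPS, §3]), we define $\mathcal F(M)$ to be the localization of $\mathcal F^\to$ at these classes.

## 4. The B-model: bases on closed cells

We prove Theorem 3.4. The irreducible components of the special fibre of $\mathfrak U_\sigma$ are complements of hyperplanes in $\mathbb P^n$. The special fibre is therefore affine, and so is $\mathfrak U_\sigma$. Put $N^\phi=\Gamma(\mathfrak U_\sigma,\mathcal H^\phi)$.

### 4.1. The special fibre

The ring $P=\mathcal O_K\langle\sigma\rangle\otimes_{\mathcal O_K}\Bbbk$ has as a basis the monomials $z^\ell$ with $\min_\sigma\ell=0$. It is generated by the finitely many monomials $z^{u_F}$. It is graded by slopes, and each graded piece has dimension at most one. Its monomial prime ideals $\mathfrak p_\rho$ correspond to the faces $\rho$, and $\mathfrak n=\mathfrak p_\sigma$ is the maximal one.

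Multiplication by $T^c$ identifies $N^\phi/\mathfrak m$ with $N^{\phi+c}/\mathfrak m$. Let $N$ be the direct sum of these spaces over all phases modulo constants. The inclusions $N^{\phi+\ell}\subset N^\phi$ make $N$ a graded $P$-module. We need two facts about it.

**(F)** *Suppose that $J'\subset J$ are monomial ideals and that $J/J'\cong P/\mathfrak p_\rho$ is generated by $z^\ell$. Then multiplication by $z^\ell$ identifies $N/\mathfrak p_\rho N$ with $JN/J'N$.*

This holds because the charts in Definition 1.2 are flat and $\mathfrak U_\sigma$ is affine.

**(S)** *For every monomial ideal $J$, we have $\bigcap_s(J+\mathfrak n^s)N=JN$.*

To see this, take a filtration of $P/J$ with quotients $P/\mathfrak p_\rho$. By (F), each graded piece of $N/JN$ then has a finite filtration by invertible modules over the integral varieties $Y_\rho\cap\mathfrak U_\sigma$. All these varieties contain $Y_\sigma^\circ$, which is nonempty. So a function equal to $1$ on $Y_\sigma^\circ$ acts injectively, and (S) follows from Krull's intersection theorem.

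**Proposition 4.1.** *The graded $P$-module $N$ is free.*

*Proof.* Let $B$ be a finite family of homogeneous elements that is linearly independent in $N/\mathfrak nN$, and let $g\in N$ be homogeneous. We shall enlarge $B$ to a finite family with the same property that generates a submodule containing $g$.

Extend $B$ to a homogeneous family $B^+$ that lifts a basis of $N/\mathfrak nN$. By (F), $B^+$ is a basis of $N/\mathfrak n^sN$ over $P/\mathfrak n^s$ for every $s$. So each homogeneous element has a unique formal expansion in $B^+$, whose coefficients are scalar multiples of monomials. Subtract from $g$ the finitely many terms that involve $B$, and call the result $g'$.

Let $J$ be the ideal generated by the monomials in the expansion of $g'$. Let $z^{\ell_1},\dots,z^{\ell_r}$ be its minimal monomial generators. Then $g'\in(J+\mathfrak n^s)N$ for all $s$. By (S), we can write
$$g'=z^{\ell_1}g_1+\dots+z^{\ell_r}g_r$$
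with homogeneous $g_i$.

The monomial $z^{\ell_i}$ does not occur in the expansion of $z^{\ell_j}g_j$ for $j\ne i$. Hence the class of $g_i$ modulo $\mathfrak n$ is the coefficient of $z^{\ell_i}$ in $g'$. This coefficient is a nonzero combination of elements of $B^+\setminus B$. Moreover, the $g_i$ have distinct degrees, because the $\ell_i$ have distinct slopes. So $B\cup\{g_1,\dots,g_r\}$ is independent modulo $\mathfrak n$, and it generates a submodule containing $g$.

The space $N$ has countable dimension over $\Bbbk$. Repeating the construction along a spanning sequence gives a generating family that is a basis modulo $\mathfrak n$. It is then a basis modulo every $\mathfrak n^s$, so it has no relations. ∎

### 4.2. Proof of Theorem 3.4

The field $\Bbbk$ is the direct limit of the rings $\Lambda_\gamma=\mathcal O_K/T^\gamma$ as $\gamma\to0$. The model $\mathfrak X$, its cover, and the sheaves $\mathcal H^\phi$ are described by finitely many finitely presented charts and transition units. Indeed, it suffices to treat one phase on each cell and generators of its lattice of slopes.

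Hence there is $\gamma_0>0$ such that, modulo $T^{\gamma_0}$, all these data are obtained from the special fibre by the extension of scalars $\Bbbk\to\Lambda_{\gamma_0}$. We take $\gamma_0$ smaller than the lattice lengths of all edges, so that the same is true of the rings $\mathcal O_K\langle\sigma\rangle$. Call a section *constant* if modulo $T^{\gamma_0}$ it is defined over $\Bbbk$.

Lift the basis of Proposition 4.1 to constant sections $b\in N^{\phi_b}$. Fix a phase $\phi$. Freeness of $N$ says that the labels with $\min_\sigma(\phi_\beta-\phi)=0$ reduce to a basis of $N^\phi/\mathfrak m$. Being constant, they also form a basis of $N^\phi/T^{\gamma_0}$ over $\Lambda_{\gamma_0}$. Since $N^\phi$ is complete and torsion-free, they form a topological basis of $N^\phi$ over $\mathcal O_K$. This is (a) for $\tau=\sigma$.

Now let $\tau<\sigma$. Extend the given phase on $\tau$ to a phase $\phi$ on $\sigma$, and let $u=\sum_{F\supset\tau}u_F$. The open set $\mathfrak U_\tau$ is the locus where $z^u$ is invertible. For every $a>0$, we therefore have
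$$\Gamma(\mathfrak U_\tau,\mathcal H^\phi)/T^a=\varinjlim_sN^{\phi-su}/T^a.$$
An affine function $\ell$ is nonnegative on $\tau$ if and only if $\ell+su\ge0$ on $\sigma$ for large $s$. So (a) for $\tau$ follows from (a) for $\sigma$.

For (b), the label $\beta'$ is a constant section of $\mathcal H^{\phi_{\beta'}}$, and the labels of $\sigma$ provide a constant basis of this module. The coefficients of $\beta'$ in this basis thus lie in $\Bbbk+T^{\gamma_0}\mathcal O_K$, which is the assertion.

For (c), the basis elements of a given degree reduce to a basis of the sections of a line bundle on $Y_\sigma^\circ$. This stratum is a point when $\dim\sigma=n$. ∎

## 5. Construction of the equivalence

We regard directed categories on the objects $L_j$, without their units, as $A_\infty$-algebras over a product of copies of $K$. Homotopy limits of such algebras are computed on the underlying complexes. Let $\widetilde{\mathcal F}$ be the one defined by the $\tilde\mu^d$.

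### 5.1. Restriction to a closed cell

Cells can only increase from the leaves of a tree to its root. Hence, for each $\sigma$, the generators whose labels do not belong to a face of $\sigma$ span a closed $A_\infty$-ideal. Let $\widetilde{\mathcal F}(\sigma)$ be the quotient. For $\tau\le\sigma$ there is a strict restriction functor $\widetilde{\mathcal F}(\sigma)\to\widetilde{\mathcal F}(\tau)$.

Let $\mathcal C(\sigma)$ be the directed linear category with morphism spaces $\operatorname{Hom}_{U_\sigma}(\mathcal L_i,\mathcal L_j)$. At a vertex $v$ all trees are constant, and $\widetilde{\mathcal F}(v)=\mathcal C(v)$.

**Proposition 5.1.** *The cohomology of $\widetilde{\mathcal F}(\sigma)$ is concentrated in degree zero. Restriction to the vertices of $\sigma$ identifies it with the subalgebra $\mathcal C(\sigma)\subset\prod_v\mathcal C(v)$.*

*Proof.* Fix $i<j$, and filter the morphism complex by the dimensions of the cells. For a label $\beta$ and a face $\tau$, put $w_\tau(\beta)=\max_v\phi_\beta(v)$, where $v$ runs over the vertices of $\tau$.

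*Step 1: norms.* If $\beta$ is a label of $\tau$, every generator $(x,\beta)$ has action within a constant of $w_\tau(\beta)$, and the constant is independent of $\beta$. To see this, write $\phi_\beta=f+\ell$ with $f$ fixed and $\ell$ affine. At $x$, the derivative of $\phi_\beta$ is nonpositive in every direction pointing into $\tau$. Thus
$$\ell(y)\le\ell(x)+C|y-x|\qquad\text{for all }y\in\tau.$$
Taking $y$ to be a vertex gives one inequality. Taking $y=x+e$ bounds the slopes of $\ell$ along the rays from above. This gives the other inequality, since $x$ is a convex combination of vertices plus a fixed element of the recession cone.

*Step 2: the first page.* The graded piece for $\tau$ is a completed direct sum of the Morse complexes of the functions $\tilde\phi_b$. Each of these computes the cohomology of the ball $\tau^1$ relative to the part of its boundary where the gradient points inward.

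Call a label *polar on $\tau$* if $\partial_e\phi<0$ for all rays $e$ of $\tau$. For a polar label, the relative cohomology has rank one, in degree $\dim\tau$. For any other label, the outward part of the boundary is a nonempty union of faces $\{\lambda_e=1\}$. All intersections of these faces are contractible, because the recession cone is simplicial. The union is therefore contractible, and the relative cohomology vanishes by duality.

By Step 1, taking cohomology commutes with the completed sum. The cohomology of the graded piece is thus the space $Q_\tau$ of series in polar labels with $w_\tau\to\infty$, placed in degree $\dim\tau$. In particular, the spectral sequence degenerates at the second page.

A generator of $Q_\tau$ is represented by a local maximum. After one crossing with a polar label, it flows to exactly one local maximum. So the first differential is the incidence sign times the expansion map, with the non-polar terms discarded.

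*Step 3: change of basis.* By Theorem 3.4(a), we can expand the labels of $\tau$ in those of $\sigma$ and conversely. Neither expansion lowers phases on $\tau$. So neither lowers $w_\tau$, and both take non-polar labels to non-polar labels. We may therefore describe every $Q_\tau$ by the labels of $\sigma$.

The first page then becomes a completed direct sum of finite complexes $E_b$, one for each basis element $b$ of $\sigma$. The complex $E_b$ has a generator of valuation $w_\tau(b)$ for each face $\tau$ on which $b$ is polar, and its differential is the cellular coboundary.

*Step 4: the complexes $E_b$.* Choose a real affine function $\ell$ on $\sigma$ that has the same slopes as $\phi_b$ along the rays, and that differs from $\phi_b$ at the vertices by an amount bounded independently of $b$. Then $b$ is polar on $\tau$ exactly when $\ell$ is bounded above on $\tau$. We may replace $w_\tau(b)$ by $\max_\tau\ell$.

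The quotient of $E_b$ by the generators of valuation greater than $c$ computes the compactly supported cohomology of the union of the faces contained in $\{\ell\le c\}$. Every other open face meets $\{\ell\le c\}$ in the empty set or in a set homeomorphic to a closed half-space. The quotient therefore computes
$$H_c^*\bigl(\sigma\cap\{\ell\le c\}\bigr).$$

If $\ell$ has negative slope along some ray, this set is an unbounded closed convex polyhedron containing no line, and the cohomology vanishes for every $c$. Otherwise the set is empty for $c<\min\ell$, and compact and convex for $c\ge\min\ell$.

So $E_b$ is filtered homotopy equivalent to zero in the first case. In the second case it is filtered homotopy equivalent to the line spanned by the sum of the vertices, with valuation $\min\ell$.

The cohomology of the completed sum thus lies in degree zero. It consists of the series in labels with positive slopes along all rays and with $\min_\sigma\ell\to\infty$. By Theorem 3.4(a), this is $\operatorname{Hom}_{U_\sigma}(\mathcal L_i,\mathcal L_j)$, embedded by restriction to the vertices. ∎

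There are no generators of negative degree. Hence the cocycles of degree zero form a subalgebra of $\widetilde{\mathcal F}(\sigma)$ on which $\tilde\mu^d=0$ for $d\ne2$. Restriction to the vertices is multiplicative and is injective on this subalgebra. Proposition 5.1 therefore gives strict quasi-isomorphisms
$$\mathcal C(\sigma)\hookrightarrow\widetilde{\mathcal F}(\sigma)$$
that commute with restriction to faces.

### 5.2. Proof of Theorem 1.3

Convergence, the $A_\infty$-relations and the description of the generators were established in Section 3. Consider the maps
$$\mathcal F^\to\longrightarrow\widetilde{\mathcal F}\longrightarrow\operatorname*{holim}_\sigma\widetilde{\mathcal F}(\sigma)\longleftarrow\operatorname*{holim}_\sigma\mathcal C(\sigma),\tag{5.1}$$
where the homotopy limits are taken over the poset of cells. The first map is a quasi-isomorphism by §3.5, and the last is one by §5.1.

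For the middle map, filter by cells. The graded piece for $\tau$ gives a diagram that is constant on $\{\sigma\ge\tau\}$ and zero elsewhere. This poset has a least element, so the homotopy limit of the diagram is the graded piece itself. Thus the middle map is also a quasi-isomorphism.

For each point of $\mathfrak X$, the cells $\sigma$ such that $\mathfrak U_\sigma$ contains it form a poset with a least element. The $U_\sigma$ are affinoid. By Tate acyclicity and rigid GAGA, the last term of (5.1) is therefore the directed part $\mathcal C^\to$ of the full dg subcategory $\mathcal C\subset\operatorname{Perf}(X)$ on the line bundles $\mathcal L_j$. In particular,
$$H^*CF(L_i,L_j)\cong\operatorname{Ext}^*_X(\mathcal L_i,\mathcal L_j)\qquad(i<j).\tag{5.2}$$
It follows that the continuation classes exist, are unique, and correspond to identity morphisms.

The right $\mathcal C^\to$-module $\hom_{\mathcal C}(-,\mathcal L_j)$ is the direct limit, along continuation classes, of the modules represented by the later copies of $\mathcal L_j$. It also inverts all continuation classes. It is therefore the localization of the module represented by $\mathcal L_j$ (see [GPS, §3.1]). Hence $\mathcal F(M)\simeq\mathcal C$, and $CF(L_i,L_j)$ computes morphisms in $\mathcal F(M)$ for all $i<j$.

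Finally, $n+1$ consecutive powers of a very ample line bundle split-generate $\operatorname{Perf}(X)$ [Or, Theorem 4]. Our collection of branes contains such powers, so $\operatorname{Perf}\mathcal F(M)\simeq\operatorname{Perf}(X)$. ∎

In particular, up to quasi-equivalence, $\mathcal F(M)$ does not depend on the bases, the Morse data or the contractions.

## 6. Examples

### 6.1. Curves

Let $\Sigma$ be a trivalent metric graph without loops. The formal scheme of [AEK, §4] is a pair-of-pants decomposition, and the functions (2.1) are a basis on an edge. At a vertex where all three angles are small, (3.3) is the map that sends a function on the thrice-punctured line to its three principal parts.

We can choose $G_x$ to send the principal part $t_{in}^{-a}$ to the function $t_{in}^{-a}$. The next crossing expands this function in the basis of the outgoing edge. This is the propagation rule of [AEK], with $b_N$ in place of $t_{out}^N$. The two categories are Morita equivalent, since both recover $\operatorname{Perf}(X)$.

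### 6.2. Hypersurfaces

Let $\Delta\subset\mathbb R^{n+1}$ be a Delzant lattice polytope with toric variety $V$. Suppose that a function $\nu$ on its lattice points induces a unimodular triangulation. Let $X\subset V$ be the zero locus of
$$W=\sum_{\alpha\in\Delta\cap\mathbb Z^{n+1}}c_\alpha T^{\nu(\alpha)}z^\alpha,\qquad c_\alpha\in\mathcal O_K^\times.$$
This is the non-Archimedean form of the setting of [Mi].

The dual decomposition of $\mathbb R^{n+1}$ consists of Delzant polyhedra whose recession cones form the fan of $V$. It defines a projective toric model of $V$ over $\mathcal O_K$ (see [Gu]). Let $\mathfrak X$ be the formal completion of the closure of $X$, and let $\Sigma$ be the tropical hypersurface.

A cell $\tau$ of codimension $k$ in $\Sigma$ is dual to a unimodular simplex of dimension $k+1$. The ambient stratum is $\mathbb P^{k+1}$, and $Y_\tau$ is a hyperplane in it with all coefficients nonzero. This gives condition 3 of Definition 1.2. It also shows that, at every point of the special fibre, some logarithmic derivative of the local equation is nonzero. Choosing the monomials of the chart so that such a derivative is tangent to the fibres gives condition 2.

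Here $M$ is the critical locus of the toric superpotential that [AAK] associates with the affine part of $X$. The stops account for the compactification.

**Corollary 6.1.** *For every such hypersurface, $\operatorname{Perf}(X)$ is equivalent to the split-closed derived Fukaya category of this critical locus. This includes hypersurfaces of every degree in projective spaces of every dimension.*

The same argument applies to a periodic unimodular triangulation, provided that the cells embed in the quotient torus. It gives hypersurfaces of general type in totally degenerate abelian varieties, for which $M$ is compact.

### 6.3. Intersection numbers

Equation (5.2) has the following numerical consequence.

**Corollary 6.2.** *Let $c_q$ be the number of essential intersection points of $L_i$ and $L_j$ of degree $q$. Then*
$$\dim\operatorname{Ext}^q_X(\mathcal L_i,\mathcal L_j)\le c_q,\qquad\chi(\mathcal L_i,\mathcal L_j)=\sum_q(-1)^qc_q.$$

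## 7. Epilogue

Two comparisons remain open. The first is to replace our trees by pseudo-holomorphic discs in the strata $M_\tau$. The second is to construct a geometric functor from $\mathcal F(M)$ to the Fukaya category of a Landau–Ginzburg model with critical locus $M$. Such a functor might single out a preferred choice of the bases in Theorem 3.4, with coefficients given by counts of discs in the ambient space.

## References

[Ab] M. Abouzaid, *Morse homology, tropical geometry, and homological mirror symmetry for toric varieties*, Selecta Math. **15** (2009), 189–270.

[AA] M. Abouzaid, D. Auroux, *Homological mirror symmetry for hypersurfaces in $(\mathbb C^*)^n$*, arXiv:2111.06543.

[AAK] M. Abouzaid, D. Auroux, L. Katzarkov, *Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces*, Publ. Math. IHÉS **123** (2016), 199–282.

[AEK] D. Auroux, A. I. Efimov, L. Katzarkov, *Lagrangian Floer theory for trivalent graphs and homological mirror symmetry for curves*, arXiv:2107.01981.

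[BL] H. Blum, Y. Liu, *Valuative independence for Calabi–Yau varieties*, arXiv:2604.27890.

[Ca] C. Cannizzo, *Categorical mirror symmetry on cohomology for a complex genus 2 curve*, Adv. Math. **375** (2020), 107392.

[CL] J. Chuang, A. Lazarev, *On the perturbation algebra*, J. Algebra **519** (2019), 130–148.

[FO] K. Fukaya, Y.-G. Oh, *Zero-loop open strings in the cotangent bundle and Morse homotopy*, Asian J. Math. **1** (1997), 96–180.

[GPS] S. Ganatra, J. Pardon, V. Shende, *Covariantly functorial wrapped Floer theory on Liouville sectors*, Publ. Math. IHÉS **131** (2020), 73–200.

[GKR] M. Gross, L. Katzarkov, H. Ruddat, *Towards mirror symmetry for varieties of general type*, Adv. Math. **308** (2017), 208–275.

[Gu] W. Gubler, *A guide to tropicalizations*, Contemp. Math. **589** (2013), 125–189.

[Ke] G. Kempf, *The Grothendieck–Cousin complex of an induced representation*, Adv. Math. **29** (1978), 310–396.

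[KS] M. Kontsevich, Y. Soibelman, *Homological mirror symmetry and torus fibrations*, arXiv:math/0011041.

[La] F. Laudenbach, *A Morse complex on manifolds with boundary*, Geom. Dedicata **153** (2011), 47–57.

[Li] Y. Li, *Valuative independence and metric SYZ conjecture*, arXiv:2605.00516.

[Ma] D. Matessi, *Lagrangian pairs of pants*, Int. Math. Res. Not. **2021**, 11306–11356.

[Me] S. Mescher, *Perturbed gradient flow trees and $A_\infty$-algebra structures on Morse cochain complexes*, arXiv:1611.07916.

[Mi] G. Mikhalkin, *Decomposition into pairs-of-pants for complex algebraic hypersurfaces*, Topology **43** (2004), 1035–1065.

[Na] D. Nadler, *Mirror symmetry for the Landau–Ginzburg A-model $M=\mathbb C^n$, $W=z_1\cdots z_n$*, Duke Math. J. **168** (2019), 1–84.

[Or] D. Orlov, *Remarks on generators and dimensions of triangulated categories*, Mosc. Math. J. **9** (2009), 153–159.

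[RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. **13** (1971), 1–89.

[Ts] Y. Tsutsui, *Graded modules associated with permissible $C^\infty$-divisors on tropical manifolds*, arXiv:2306.08905.

[We] K. Wehrheim, *Smooth structures on Morse trajectory spaces, featuring finite ends and associative gluing*, arXiv:1205.0713.
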